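\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FB}{\mathit{FB}}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\GFT}{\mathit{GFT}}

\begin{document}
\title{The Best of Both Worlds Without a Prior:\\ Gains-From-Trade Guarantees for Every Equilibrium\\ of a Market-Clearing Mechanism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the theorem of \citet{MS83}, no voluntary and budget-balanced trading mechanism is always efficient. Recent work shows that a constant fraction of the first-best \emph{gains from trade} is attainable in very general markets. Beyond bilateral trade, however, the known mechanisms are built from the traders' distributions. An exchange usually knows no distributions: it collects bids and clears the market.

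We show that clearing the market suffices, provided that a public coin, flipped before the bidding, decides whether the highest or the lowest clearing prices are used. In a double auction, \emph{every} equilibrium in undominated strategies\ \ 1)~attains at least $1/e$ of the first-best gains from trade, for any number of traders with any independent bounded distributions, and\ \ 2)~loses in expectation at most the gains of a single trade. In matching markets, even with multi-dimensional types on both sides, every such equilibrium attains a universal constant fraction of the first-best. It is also asymptotically efficient when participation is slightly uncertain. The mechanism is strongly budget balanced in every trade.
\end{abstract}

\section{Introduction}

A two-sided market brings together sellers, who have private costs, and buyers, who have private values. Its purpose is to create \emph{gains from trade} (GFT): the total value of those who buy, less the total cost of those who sell. \citet{MS83} showed that a mechanism that is voluntary and needs no subsidy cannot always attain the maximal, or \emph{first-best}, GFT. The literature has responded with two kinds of guarantees.

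\paragraph{Guarantees at Every Market Size}
In bilateral trade, one can let a random party make a take-it-or-leave-it offer \citep{BCWZ17}. \citet{DMSW22} proved that this attains a constant fraction of the first-best. \citet{BRTW26} extended the result to single-dimensional matching markets, and \citet{BWZ26} raised the constant to $1/e$. The optimal mechanism guarantees exactly $1/2$ in bilateral trade \citep{LQRW26}, in matching markets \citep{BLWZ26,LQW26}, and with multi-dimensional types \citep{BCWWX26}. With more than two traders, all of these mechanisms require a designer who knows the distributions. They maximize virtual surplus, or solve a program whose input is the prior.

\paragraph{Guarantees in Large Markets}
Other mechanisms are \emph{detail-free}: their rules do not refer to distributions, as \citet{Wilson87} advocated. The Trade Reduction mechanism of \citet{McAfee92} attains a $1-1/q$ fraction of the first-best when $q$ trades are efficient. The textbook call market, or \emph{$k$-double auction}, crosses the bids with the asks, and its nontrivial equilibria approach efficiency as the market grows \citep{SW89,RSW94,CS06}. In a small market, both may realize no gains at all.

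\paragraph{The Best of Both Worlds}
\citet*{BCGZ18} (henceforth BCGZ) asked for a single simple mechanism with both kinds of guarantees. They gave a hybrid that is asymptotically efficient and attains $1/4$ of the GFT of the optimal mechanism. As they point out, such a pair of guarantees matters most when the rules are fixed, say by regulation, before the market is known. Yet their hybrid computes its offers from the distributions. We ask whether one set of rules, written with no knowledge of the distributions, can have both guarantees.

\subsection{Our Results}

We show that the classical market-clearing mechanism does, after one change. A profile of bids generally admits a range of clearing prices. The \emph{Coin-Flip mechanism} announces, by a fair coin and before bids are placed, whether it will use the top or the bottom of this range. The side that the coin favors has a dominant strategy, which is to bid truthfully. The other side bids strategically. Our guarantees hold in all of the resulting equilibria, which we never need to compute.

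\subsubsection{Double Auctions}

With identical items, the two outcomes of the coin are the well-known buyer's-bid and seller's-offer double auctions.

\begin{theorem}[See Theorem~\ref{thm:da}]
In a double auction with independent values and costs, every equilibrium in undominated strategies of the Coin-Flip mechanism has the following two properties.
\begin{itemize}
\item Its expected GFT is at least $1/e$ of the first-best.
\item Its expected loss is at most the expected gains of one trade: the $q$-th best efficient trade, where $q$ is the number of trades executed (or $1$ if there are none).
\end{itemize}
\end{theorem}

The constant equals the one that \citet{BWZ26} obtain using the prior, and no mechanism can guarantee more than $1/2$. The second property has a short proof and needs no smoothness. With $N$ traders on each side and densities bounded away from zero, the same proof gives a relative loss of $O(1/N^2)$ (Corollary~\ref{cor:rate}). Neither the distributions nor the equilibrium need be symmetric.

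\subsubsection{Matching Markets}

Our main result is for matching markets. Traders belong to public classes, and some pairs of classes may trade. Each trader may have a different private value or cost for each class of partners, and these numbers may be arbitrarily correlated. This includes the matching markets of BCGZ. With singleton classes it is the general assignment market of \citet{SS71}, with private information on both sides.

\begin{theorem}[See Theorem~\ref{thm:main}]
In a matching market with types that are independent across traders, every equilibrium in undominated strategies of the Coin-Flip mechanism has the following two properties.
\begin{itemize}
\item Its expected GFT is at least $1/360$ of the first-best, and at least $1/18$ of it if nobody overbids.
\item Suppose that values and costs lie in $[0,1]$, each side has at most $N$ traders, each trader is absent with probability at least $\delta$, and $K$ pairs of classes may trade. Then the expected loss is at most $\frac K2\sqrt{N/\delta}$.
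\end{itemize}
\end{theorem}

To our knowledge, these are the first constant-factor GFT guarantees for the equilibria of a market-clearing mechanism with more than two traders. The previous guarantee at this level of generality \citep{BCWWX26} has a better constant. It is proved by duality, for a mechanism that depends on the prior and is only interim individually rational.

The main difficulty is that a buyer's bids interfere with each other. To profit from a seller who is only rarely cheap, he must place a demanding bid on her, alongside his bids on other sellers. When she does turn out to be cheap, prices may fall throughout the market, and he may be assigned to someone else at a much smaller profit. We use an entropy argument to show that few types of sellers can move prices in this way, unless the sellers already earn a lot.

These results differ in form from those of BCGZ. Only one side is truthful. Our large-market guarantees hold in expectation rather than ex post, and the one for matching markets is additive. In return, the designer needs no prior, the constant is relative to the first-best, and the budget is exactly balanced.

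\subsection{Additional Related Work}

The $k$-double auction goes back to \citet{CS83} and \citet{Wilson85}. \citet{RSW94} proved a relative loss of $O(1/N^2)$ for symmetric equilibria of smooth i.i.d.\ markets, and \citet{SW02} showed that no mechanism has a better worst-case rate. \citet{CS06} obtained the rate $1/N^{2-\alpha}$, for every $\alpha>0$, in a model that allows asymmetry, several units per trader, and general pricing rules.

The price of anarchy of market clearing has been studied for the \emph{welfare} of one-sided markets \citep{BLNP14}. Welfare bounds say little about GFT, which can be a tiny part of welfare. Bounding all equilibria by means of a few deviations is the method of \citet{Rou15} and \citet{ST13}. Random absence as a route to large-market efficiency is due to \citet{Swi01} and \citet{FILRS16}; see also \citet{CT16}. Our bounds on the influence of individual traders are in the spirit of \citet{AS00}. Other ways to reduce the reliance on priors in two-sided markets include recruiting extra traders \citep{BGG20} and pricing from samples \citep{DMSWW25}.

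\section{Preliminaries}

\subsection{Model and Definitions}

\paragraph{Traders and Goods}
There are $n$ buyers and $m$ sellers, and each takes part in at most one trade. Each side is partitioned into public classes. A \emph{good} is a pair of a buyer class and a seller class that may trade with each other, and $K$ is the number of goods. The \emph{double-auction} setting has one class on each side, and \emph{bilateral trade} is its special case $n=m=1$.

\paragraph{Types and Utilities}
The type $v_i$ of buyer $i$ lists a value $v_{ig}$ for each good $g$ of his class. The type $c_j$ of seller $j$ lists costs $c_{jg}$. If $i$ and $j$ can trade the good $g$, we call them \emph{neighbors} and write $v_{ij}=v_{ig}$ and $c_{ij}=c_{jg}$. A value of $-\infty$ or a cost of $+\infty$ rules a good out, and a trader who rules out all goods is \emph{absent}. Finite values and costs are bounded, by a constant that the mechanism need not know. Types are independent across traders, and their distributions are otherwise arbitrary. Traders are risk neutral with quasi-linear utilities.

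\paragraph{Benchmark}
The GFT of a matching is the sum of $v_{ij}-c_{ij}$ over its edges. We write $\OPT$ for the largest GFT of any matching at the realized types, and $\FB=\E[\OPT]$. We write $x^+=\max\{x,0\}$.

\subsection{Competitive Prices}

A \emph{reported market} $X$ consists of a bid vector $b_i$ for each buyer and an ask vector $a_j$ for each seller, in the same format as types but with no bound on their size. Let $W(X)$ be the maximum weight of a matching under the weights $b_{ij}-a_{ij}$. We write $X-j$ for the market without trader $j$. The \emph{marginal contribution} of seller $j$ is
\[
w_j(X)=W(X)-W(X-j)\ge0 .
\]

\begin{theorem}[\citealp{Shapley62,Leonard83}; see \citealp{RS90}, Chapter~8]\label{thm:assignment}
Let $X$ be a reported market.
\begin{enumerate}
\item $w_j(X)$ weakly increases if a buyer is added or another seller is removed.
\item Fix any maximum-weight matching. Let $y_i=b_{ij}-a_{ij}-w_j(X)$ if buyer $i$ is matched to $j$, and $y_i=0$ if he is unmatched. Then $y_i\ge0$, unmatched sellers have $w_j(X)=0$, and $y_i+w_j(X)\ge b_{ij}-a_{ij}$ for all neighbors $i,j$.
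\end{enumerate}
\end{theorem}

The next fact follows by considering each possible partner of buyer $i$.

\begin{observation}\label{obs:score}
Call $b_{ij}-a_{ij}-w_j(X-i)$ the \emph{score} of seller $j$ for buyer $i$. Then $W(X)-W(X-i)$ is the positive part of the largest score. If the largest score is positive, every maximum-weight matching matches $i$ to a seller who attains it.
\end{observation}

\subsection{The Offering Inequality of Bei, Wu, and Zhou}

The following inequality bounds the first-best of bilateral trade by the profits from take-it-or-leave-it offers. We will apply it to auxiliary distributions that we construct from an equilibrium. Appendix~\ref{app:offering} reproduces its proof.

\begin{theorem}[\citealp{BWZ26}]\label{thm:offering}
Let $v$ and $c$ be independent extended-real random variables, with $v$ bounded above and $c$ bounded below. Let
\[
\Pi_B=\E_v\Bigl[\sup_{p}\,(v-p)^+\Pr[c\le p]\Bigr],\qquad
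\Pi_S=\E_c\Bigl[\sup_{p}\,(p-c)^+\Pr[v\ge p]\Bigr].
\]
Then $\E[(v-c)^+]\le\frac e2(\Pi_B+\Pi_S)$.
\end{theorem}

\section{Shortcomings of Truthful Mechanisms and of Fixed Pricing Rules}

This section collects three essentially folklore facts that explain the form of our mechanism. First, a detail-free mechanism with a constant guarantee cannot be truthful for both sides.

\begin{observation}
Suppose that a direct mechanism for bilateral trade is Bayesian incentive compatible, interim individually rational, and ex-ante weakly budget balanced under every independent prior. Then it guarantees no positive fraction of $\FB$.
\end{observation}

\begin{proof}
Priors with one or two points show that the three properties hold at every profile. Let $x(v,c)$ be the probability of trade, and $x_0=\inf_{v>c}x(v,c)$. By reporting slightly more than $c$, the buyer secures utility arbitrarily close to $x_0(v-c)$. The seller can do likewise. Budget balance gives $x(v,c)\ge2x_0$ for all $v>c$, so $x_0=0$.
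\end{proof}

Second and third, no fixed $k$-double auction works. In bilateral trade, this auction trades when the bid $b$ is at least the ask $a$, at the price $kb+(1-k)a$.

\begin{example}
Let $0<k<1$, $v=1$ and $c=0$. Bidding $0$ and asking $1$ is an equilibrium with no trade. Both strategies are undominated, since each is the unique best reply to some action of the opponent.
\end{example}

\begin{example}
Let $k=1$ and $v=H$, and let $c\in[0,H]$ satisfy $\Pr[c\le H-t]=1/(1+t)$ for $t\in[0,H]$. Against a truthful seller, the bid $H-t$ earns $t/(1+t)$, so the buyer bids $0$. The GFT is below $1$, while $\FB=\ln(1+H)$. The case $k=0$ is symmetric.
\end{example}

For risk-neutral traders, choosing $k\in\{0,1\}$ by a coin \emph{after} the bidding is the same as $k=1/2$. So the coin must be announced first.

\section{The High-Price, Low-Price, and Coin-Flip Mechanisms}

\begin{definition}[High-Price, Low-Price, and Coin-Flip Mechanisms]
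Each mechanism collects a reported market $X$ and executes a maximum-weight matching, breaking ties arbitrarily.
\begin{itemize}
\item In the \emph{High-Price mechanism}, a buyer $i$ who is matched to $j$ pays her $a_{ij}+w_j(X)$.
\item In the \emph{Low-Price mechanism}, he pays her $b_{ij}-\bigl(W(X)-W(X-i)\bigr)$.
\item The \emph{Coin-Flip mechanism} chooses one of the two by a fair coin, announces the choice, and runs it.
\end{itemize}
\end{definition}

These are the highest and the lowest competitive prices of the reported market. By Theorem~\ref{thm:assignment}, each price lies between the ask and the bid, and all trades in the same good have the same price. All three mechanisms run in polynomial time and are strongly budget balanced in each trade. A buyer \emph{overbids} if some bid of his exceeds his value, and a seller overbids if some ask of hers is below her cost. A trader who does not overbid never has negative utility.

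Negating all numbers and exchanging the two sides turns the Low-Price mechanism into the High-Price mechanism. We therefore give definitions and proofs for the latter only.

In the High-Price mechanism each seller receives her VCG payment. Truthful asking is thus dominant for her, and gives her utility $w_j(X)$. Given a distribution of the others' bids, let $u_i(v_i)\ge0$ be the supremum of the expected utility of buyer $i$ with type $v_i$ over all fixed bids $b\le v_i$, when ties are broken against him.

\begin{definition}[Equilibrium]\label{def:eq}
An \emph{equilibrium} of the High-Price mechanism is a joint distribution of types, bids, and a maximum-weight matching, in which types follow the prior and:
\begin{enumerate}
\item[(E1)] sellers ask truthfully;
\item[(E2)] each trader's type is independent of the profile of the others' types and bids;
\item[(E3)] the expected utility of each buyer $i$ is at least $\E[u_i(v_i)]$.
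\end{enumerate}
An equilibrium of the Coin-Flip mechanism consists of one equilibrium for each outcome of the coin.
\end{definition}

Every Bayes--Nash equilibrium in undominated strategies, pure or mixed, satisfies this definition under any tie-breaking rule.\footnote{For finite type spaces, equilibria in this sense always exist, even without overbidding. Treat each buyer type as a player whose bids are at most his values. Bids below all possible costs never trade, so the action sets can be taken compact. The theorem of \citet{SZ90} then supplies a tie-breaking rule under which a mixed equilibrium exists. For existence in double auctions with atomless types, see \citet{JS05}.} So does every coarse correlated equilibrium in which sellers are truthful and the buyers' strategies are drawn independently of the types. If (E3) holds only up to some regret, then each of our guarantees falls by at most the total regret. So the traders need not know the prior either, if they learn to bid without regret.

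Let $\GFT^H$ and $\GFT^L$ be the expected GFT under the two outcomes of the coin, and let $\GFT$ be their average. In the High-Price equilibrium, let
\[
U^H=\sum_i\E[u_i(v_i)],\qquad V^H=\sum_j\E[w_j(X)].
\]
Define $U^L$ (for sellers) and $V^L$ (for buyers) symmetrically. Since payments cancel,
\begin{equation}\label{eq:account}
U^H+V^H\le\GFT^H,\qquad U^L+V^L\le\GFT^L .
\end{equation}

\section{Double Auctions}

\subsection{The Coin-Flip Mechanism for Double Auctions}

In this section, values $v_i$ and costs $c_j$ are real numbers. The mechanism sorts the $n+m$ bids and asks together, and the $m$ highest traders end up holding the $m$ items. The high price is the $m$-th highest number, and the low price is the $(m+1)$-st. Here overbidding is weakly dominated by bidding truthfully.

Let $v_{(r)}$ be the $r$-th highest value and $c_{(r)}$ the $r$-th lowest cost. Let $\gamma_r=(v_{(r)}-c_{(r)})^+$, with $\gamma_r=0$ for $r>\min\{n,m\}$. Then $\gamma_1\ge\gamma_2\ge\cdots$ and $\OPT=\sum_r\gamma_r$.

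\begin{theorem}\label{thm:da}
Fix any equilibrium of the Coin-Flip mechanism in a double auction.
\begin{enumerate}
\item $\GFT\ge\FB/e$.
\item Suppose that nobody overbids. Let $q$ be the number of trades executed, or $1$ if there are none. Then
\[
\GFT\ \ge\ \FB-\E[\gamma_q]\ \ge\ \E\bigl[(1-1/q)\,\OPT\bigr].
\]
This also holds for each outcome of the coin separately.
\end{enumerate}
\end{theorem}

In particular, the loss is at most $\E[\gamma_1]$. Efficiency therefore tends to $1$ in any sequence of markets in which the best single trade accounts for a vanishing share of $\FB$. In smooth markets the convergence is faster.

\begin{corollary}\label{cor:rate}
Suppose that every value and cost is supported on $[0,1]$ with a density of at least $\eta>0$, and let $N=\min\{n,m\}\ge3$. Every equilibrium without overbidding satisfies
\[
\FB-\GFT\le\frac{2}{\eta(N-2)}\qquad\text{and}\qquad
\frac{\GFT}{\FB}\ge1-\frac{12}{\eta^3N(N-2)} .
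\]
\end{corollary}

\subsection{Proof of Theorem~\ref{thm:da}}

\paragraph{Constant-factor guarantee}
A bidder knows neither his partner nor his competitors' bids, so we cannot split the market into bilateral games. Instead, we build one auxiliary bilateral instance for each rank $r$. Its seller is at least as hard to buy from as the equilibrium market, and its buyer is at least as hard to sell to. The gains that this removes will be covered by the utility of the truthful side.

Let $P$ be the price in the High-Price equilibrium and $Q$ the price in the Low-Price equilibrium. Define the nondecreasing function $\varphi$ and the nonincreasing function $\psi$ by
\[
\varphi(v)=\sup_p\,(v-p)^+\Pr[P\le p],\qquad
\psi(c)=\sup_p\,(p-c)^+\Pr[Q\ge p].
\]
The $m$-th highest bid in $X-i$ is at most $P$. So a buyer who bids slightly above $p$ wins with probability at least $\Pr[P\le p]$, and he pays at most his bid. Thus $u_i\ge\varphi$, and symmetrically for sellers. Summing over ranks $r\le\min\{n,m\}$,
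\begin{equation}\label{eq:phi}
\sum_r\E[\varphi(v_{(r)})]\le U^H,\qquad \sum_r\E[\psi(c_{(r)})]\le U^L .
\end{equation}

Fix such an $r$. Let $F(t)=\Pr[v_{(r)}\ge t]$ and $G(t)=\Pr[c_{(r)}\le t]$. Let $\tilde v$ and $\tilde c$ be independent, with
\begin{align*}
\Pr[\tilde v\ge t]&=\tilde F(t):=\min\{F(t),\Pr[Q\ge t]\},\\
\Pr[\tilde c\le t]&=\tilde G(t):=\min\{G(t),\Pr[P\le t]\}.
\end{align*}
In this instance $\Pi_B\le\E[\varphi(\tilde v)]\le\E[\varphi(v_{(r)})]$. The first step uses $\tilde G(t)\le\Pr[P\le t]$, and the second uses $\tilde F\le F$. Similarly, $\Pi_S\le\E[\psi(c_{(r)})]$. By Theorem~\ref{thm:offering},
\[
\int\tilde F\tilde G\,dt=\E[(\tilde v-\tilde c)^+]\le\frac e2\,\E\bigl[\varphi(v_{(r)})+\psi(c_{(r)})\bigr].
\]
Next, $G(t)-\tilde G(t)\le\Pr[c_{(r)}\le t<P]$, so $\int(G-\tilde G)\,dt\le\E[(P-c_{(r)})^+]$. Likewise, $\int(F-\tilde F)\,dt\le\E[(v_{(r)}-Q)^+]$. All four functions take values in $[0,1]$, so $FG\le\tilde F\tilde G+(G-\tilde G)+(F-\tilde F)$. Since $v_{(r)}$ and $c_{(r)}$ are independent,
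\[
\E[\gamma_r]=\int FG\,dt\le\frac e2\,\E\bigl[\varphi(v_{(r)})+\psi(c_{(r)})\bigr]+\E[(P-c_{(r)})^+]+\E[(v_{(r)}-Q)^+].
\]
A truthful seller earns $(P-c_j)^+$ at the high price, and a truthful buyer earns $(v_i-Q)^+$ at the low price. Summing over $r$ and using \eqref{eq:phi} and \eqref{eq:account},
\[
\FB\le\frac e2\,(U^H+U^L)+V^H+V^L\le e\cdot\GFT .
\]

\paragraph{One-trade guarantee}
Consider the High-Price equilibrium and fix a realization. Rank the traders by their bids, consistently with the allocation. Let $P\le P'$ be the $m$-th and $(m-1)$-st highest bids, with $P'=\infty$ if $m=1$. Call the top $m-1$ traders \emph{safe}, and let $q_0$ be the number of safe buyers. Then $q\le q_0+1$.

A buyer who deviates to a truthful bid earns $(v_i-x)^+$, where $x$ is the $(m-1)$-st highest of the other bids. Indeed, if $v_i>x$ he wins at the price $x$, and otherwise he loses or pays $v_i$. For a safe buyer $x=P$, and $v_i\ge P'$ because he does not overbid. For any other buyer $x=P'$.

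Let $T$ be the sum of these deviation utilities and of the sellers' actual utilities. Then $\E[T]\le U^H+V^H\le\GFT^H$. Let $d(t)$ be the number of values above $t$, and $s(t)$ the number of costs below $t$. Then
\[
T=\int_{-\infty}^Ps(t)\,dt+\int_P^{P'}q_0\,dt+\int_{P'}^\infty d(t)\,dt,
\qquad
\OPT=\int_{-\infty}^\infty\min\{d(t),s(t)\}\,dt .
\]
There are $m-1-q_0$ safe sellers, all with cost at least $P'$. So $s(t)\le q_0+1$ for $t<P'$. Hence the integrand of $\OPT$ exceeds that of $T$ by at most $1$, and only on the set
\[
I=\bigl\{t\in(P,P')\ \big|\ \min\{d(t),s(t)\}=q_0+1\bigr\}.
\]
Writing $|I|$ for its length, we obtain
\begin{equation}\label{eq:gap}
\FB-\GFT^H\le\E\bigl[|I|\bigr].
\end{equation}
Every $t\in I$ lies between $c_{(q_0+1)}$ and $v_{(q_0+1)}$. So $|I|\le\gamma_{q_0+1}\le\gamma_q\le\OPT/q$. \qed

\medskip
The second argument uses only that no buyer gains by always bidding truthfully. It therefore applies to undominated Bayes--Nash equilibria under arbitrarily correlated private values as well.

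\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Let $J=(P,P')\cap[0,1]$, so that $I\subseteq J$. For a seller $j$ and $k\in\{m-1,m\}$, let $J_{jk}$ be the set of points of $[0,1]$ strictly between the $k$-th and $(k-1)$-st highest bids in $X-j$. If $c_j\in J_{jk}$, then $j$ is the only trader with the $k$-th highest bid. For fixed $k$ these events are disjoint, so (E2) gives $\eta\sum_j\E[|J_{jk}|]\le1$.

If $j$ is not among the top $m$ traders, then $J=J_{jm}$. If she is among the top $m-2$, then $J=J_{j,m-1}$. This covers at least $m-2$ sellers, so $(m-2)\E[|J|]\le2/\eta$. By \eqref{eq:gap} and symmetry, the first bound follows. For the second, any $N$ disjoint buyer--seller pairs show that $\FB\ge\eta^2N/6$.
\end{proof}

\section{Main Results for Matching Markets}

\subsection{The Coin-Flip Mechanism for Matching Markets}

\begin{theorem}\label{thm:main}
Fix any equilibrium of the Coin-Flip mechanism in a matching market, and let $N=\max\{n,m\}$.
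\begin{enumerate}
\item $\GFT\ge\FB/360$. If nobody overbids, then $\GFT\ge\FB/18$.
\item If all finite values and costs lie in $[0,1]$, and each trader is absent with probability at least $\delta>0$, then $\GFT\ge\FB-\frac K2\sqrt{N/\delta}$.
\end{enumerate}
\end{theorem}

So if $K$ and $\delta$ are fixed and $\FB$ grows linearly in $N$, then every equilibrium attains a $1-O(1/\sqrt N)$ fraction of the first-best. If traders are never absent, the mechanism can supply the uncertainty itself.

\begin{corollary}
Modify the Coin-Flip mechanism by first excluding each trader independently with probability $\delta=N^{-1/3}/4$, without telling the others. Every equilibrium has $\GFT\ge\FB/640$. If all finite values and costs lie in $[0,1]$, it also has $\GFT\ge\FB-(K+1)N^{2/3}$.
\end{corollary}

\begin{proof}
Treat excluded traders as absent. The resulting market has first-best at least $(1-\delta)^2\FB\ge\frac9{16}\FB$. In the $[0,1]$ case this is also at least $\FB-2\delta N$. Now apply Theorem~\ref{thm:main}.
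\end{proof}

We prove the second part of Theorem~\ref{thm:main} here, and the first in Section~\ref{sec:constant}.

\subsection{Proof of the Large-Market Guarantee}

Consider the High-Price equilibrium. For a good $g$, let $P_g(X)\in[0,1]$ be the minimum of $1$ and of $c_{jg}+w_j(X)$ over the sellers $j$ of $g$. By Theorem~\ref{thm:assignment}(1), removing a seller weakly raises $P_g$. Let
\[
\Delta_j=\sum_g\bigl(P_g(X-j)-P_g(X)\bigr)\ge0 .
\]

Let $i^*$ be an additional copy of buyer $i$ who bids $v_i$. By Observation~\ref{obs:score}, adding $i^*$ to $X$ raises $W$ by $\max_g(v_{ig}-P_g(X))^+$. The same holds with $X-j$ in place of $X$. Subtracting,
\[
w_j(X+i^*)-w_j(X)=\max_g\bigl(v_{ig}-P_g(X)\bigr)^+-\max_g\bigl(v_{ig}-P_g(X-j)\bigr)^+\le\Delta_j .
\]
Let $y_i^*\ge0$ be the utility of $i$ if he deviates to the truthful bid and ties are broken against him. By Theorem~\ref{thm:assignment}, each neighbor $j$ satisfies
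\[
v_{ij}-c_{ij}\le y_i^*+w_j(X-i+i^*)\le y_i^*+w_j(X+i^*)\le y_i^*+w_j(X)+\Delta_j .
\]
Sum over a first-best matching and take expectations. This gives
\[
\FB\le U^H+V^H+\sum_j\E[\Delta_j].
\]

Let $A_j$ be the event that seller $j$ is absent. By (E2), $\E[P_g(X-j)]=\E[P_g(X)\mid A_j]$. The events $A_j$ are independent and $P_g(X)$ has variance at most $1/4$. So by Cauchy--Schwarz,
\[
\sum_j\E\bigl[P_g(X-j)-P_g(X)\bigr]
=\operatorname{Cov}\Bigl(P_g(X),\ \sum_j\frac{\one_{A_j}}{\Pr[A_j]}\Bigr)\le\frac12\sqrt{N/\delta}.
\]
Summing over the $K$ goods and using \eqref{eq:account} proves the bound for $\GFT^H$. The bound for $\GFT^L$ follows by the reflection $x\mapsto1-x$. \qed

\section{Proof of the Constant-Factor Guarantee for Matching Markets}\label{sec:constant}

Fix an equilibrium of the High-Price mechanism, with random reported market $X$. Suppose that buyer $i$ deviates to a fixed bid vector $b$, so that the score of seller $j$ is $b_{ij}-c_{ij}-w_j(X-i)$. We say that $b$ is \emph{active} if some score is positive, and we let $\pi_i(b)$ be the probability of this event. We say that $b$ \emph{selects} $j$ if her score is positive and strictly larger than all others. In that case $i$ trades with $j$, by Observation~\ref{obs:score}.

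The next definition says that a buyer's bids do not interfere much. If $b$ is rarely active, then a seller whose cost is well below the bid on her is selected with constant probability, however rare her type is.

\begin{definition}[Targetable Equilibrium]
The equilibrium is \emph{$(\kappa,\rho)$-targetable at cost $C$} if there are numbers $h_i\ge0$ and functions $z_j(c_j)\ge0$, with $\sum_ih_i+\sum_j\E[z_j(c_j)]\le C$, such that the following holds. For every buyer $i$, bid $b$, neighbor $j$, and almost every $c_j$ with $b_{ij}-c_{ij}>h_i+z_j(c_j)$,
\[
\Pr[b\text{ selects }j\mid c_j]\ \ge\ \rho\bigl(1-\kappa\,\pi_i(b)\bigr).
\]
\end{definition}

Note that one function $z_j$ must serve all buyers and all bids. The guarantee follows from three lemmas.

\begin{lemma}\label{lem:reduction}
If the High-Price and Low-Price equilibria are $(\kappa,\rho)$-targetable at costs $C^H$ and $C^L$, where $\kappa,\rho>0$, then
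\[
\FB\le\Bigl(\kappa+\frac e{2\rho}\Bigr)(U^H+U^L)+C^H+C^L .
\]
\end{lemma}

\begin{lemma}\label{lem:general}
Every High-Price equilibrium is $(128,\frac1{16})$-targetable at cost $180\,V^H$.
\end{lemma}

\begin{lemma}\label{lem:conservative}
Every High-Price equilibrium without overbidding is $(2,\frac12)$-targetable at cost $4\,\GFT^H$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Since $128+8e<180$, Lemmas~\ref{lem:reduction} and~\ref{lem:general} and \eqref{eq:account} give $\FB\le180(\GFT^H+\GFT^L)=360\,\GFT$. Without overbidding, Lemmas~\ref{lem:reduction} and~\ref{lem:conservative} give $\FB\le(6+e)(\GFT^H+\GFT^L)\le18\,\GFT$.
\end{proof}

We now prove the first two lemmas. The third is proved in Appendix~\ref{app:conservative}.

\subsection{Proof of Lemma~\ref{lem:reduction}}

The High-Price equilibrium provides $u_i$, $h_i$ and $z_j$, and the Low-Price equilibrium provides $u_j$, $h_j$ and $z_i$. As in proofs of prophet inequalities, we discount each trader by a multiple of what he or she can already earn. Let
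\begin{align*}
\lambda_i&=\kappa u_i(v_i)+h_i+z_i(v_i), & \tilde v_{ig}&=v_{ig}-\lambda_i,\\
\lambda_j&=\kappa u_j(c_j)+h_j+z_j(c_j), & \tilde c_{jg}&=c_{jg}+\lambda_j .
\end{align*}
The discounted types are independent across traders. Let $\OPT_g$ be the optimal GFT of the double auction between the two classes of $g$, with values $\tilde v_{ig}$ and costs $\tilde c_{jg}$. Splitting a first-best matching by goods,
\begin{equation}\label{eq:split}
\OPT\le\sum_i\lambda_i+\sum_j\lambda_j+\sum_g\OPT_g .
\end{equation}
The first two sums have total expectation at most $\kappa(U^H+U^L)+C^H+C^L$.

Let $\mu_g(p)=\sum_j\Pr[\tilde c_{jg}\le p]$, where $j$ ranges over the sellers of $g$. Let $\varphi_g(x)=\sup_p(x-p)^+\mu_g(p)$, and define $\psi_g$ symmetrically. Apply Theorem~\ref{thm:offering} to the $r$-th highest discounted value and the $r$-th lowest discounted cost for $g$. The latter is at most $p$ with probability at most $\mu_g(p)$. Summing over $r$,
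\[
\E[\OPT_g]\le\frac e2\Bigl(\sum_i\E[\varphi_g(\tilde v_{ig})]+\sum_j\E[\psi_g(\tilde c_{jg})]\Bigr),
\]
where the sums are over the traders of $g$. By \eqref{eq:split} and symmetry, it remains to prove the following.

\begin{claim}
For every buyer $i$ and almost every type $v_i$, we have $\sum_g\varphi_g(\tilde v_{ig})\le u_i(v_i)/\rho$.
\end{claim}

\begin{proof}
Write $u=u_i(v_i)$. Choose any set of goods of $i$ and any prices $p_g<\tilde v_{ig}$ for them. Choose $\varepsilon>0$ so small that each $x_g=\tilde v_{ig}-p_g-\varepsilon$ is positive. Let $b$ bid $p_g+h_i+\varepsilon$ on the chosen goods and $-\infty$ on the rest, and let $\pi=\pi_i(b)$.

On each chosen good, the value exceeds the bid by at least $\kappa u+x_g$. So $b\le v_i$, and the buyer earns at least $\kappa u+x_g$ whenever he buys $g$. He buys something whenever $b$ is active. If $\pi>0$, this gives $u>\kappa u\pi$. So in all cases $\kappa\pi<1$.

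If $\tilde c_{jg}\le p_g$, then $b_{ij}-c_{ij}>h_i+z_j(c_j)$. The events that $b$ selects different sellers are disjoint. Targetability therefore gives
\[
u\ \ge\ \kappa u\pi+\rho(1-\kappa\pi)\sum_gx_g\,\mu_g(p_g).
\]
Rearranging and dividing by $1-\kappa\pi$ gives $\sum_gx_g\mu_g(p_g)\le u/\rho$. Let $\varepsilon\to0$, and take the supremum over the chosen goods and prices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:general}}

Write $w_j=w_j(X)$, and let $\ell_j=4\,\E[w_j\mid c_j]$, which is a function of $c_j$. By Markov's inequality,
\begin{equation}\label{eq:markov}
\Pr[w_j>\ell_j\mid c_j]\le1/4 .
\end{equation}
Let $\sigma_i=w_j$ if buyer $i$ is matched to $j$ in equilibrium, and $\sigma_i=0$ if he is unmatched. The nonzero numbers $\sigma_i$ are exactly the nonzero numbers $w_j$. Our first claim lets us use the single vector $(w_j)$ for all buyers.

\begin{claim}\label{cl:remove}
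For all $i$ and $j$, we have $w_j-\sigma_i\le w_j(X-i)\le w_j$.
\end{claim}

\begin{proof}
The upper bound is Theorem~\ref{thm:assignment}(1). For the lower bound, take $y_i$ from Theorem~\ref{thm:assignment}(2). Deleting the edge of $i$, if any, gives $W(X-i)\ge W(X)-y_i-\sigma_i$. The payoffs in that theorem sum to $W(X)$ and cover every edge, so $W(X-i-j)\le W(X)-y_i-w_j$. Subtract the second inequality from the first.
\end{proof}

\paragraph{Few types move prices}
Fix a scale $t>0$. Call seller $j$ \emph{rich} if $\ell_j\ge t$. We summarize the market at scale $t$ by $O_t=(Y,Z)$, where
\[
Y_j=\begin{cases}c_j&\text{if $j$ is rich,}\\ *&\text{otherwise,}\end{cases}
\qquad
Z_j=\bigl\lfloor\min\{w_j,\ell_j\}/t\bigr\rfloor .
\]
Call a type $c_j$ \emph{$t$-bad} if one of the following holds.
\begin{enumerate}
\item[(a)] The type makes $j$ rich, or $\Pr[j\text{ is rich}]>1/2$.
\item[(b)] Condition (a) fails, and the law of $O_t$ given $c_j$ is at total variation distance more than $3/8$ from its law given that $j$ is not rich.
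\item[(c)] Some buyer $i$ has $\Pr[\sigma_i>t\mid c_j]>\Pr[\sigma_i>t]+1/4$.
\end{enumerate}
Let $\zeta_j(c_j)$ be the Lebesgue measure of the set of $t>0$ for which $c_j$ is $t$-bad.

\begin{claim}\label{cl:bad}
$\sum_j\E[\zeta_j(c_j)]\le44\,V^H$.
\end{claim}

\begin{proof}
We bound the expected number of sellers who satisfy each condition, and integrate over $t$. Note that $\sum_j\E[\ell_j]=4V^H$.

Condition (a) has probability at most $2\Pr[\ell_j\ge t]$. It contributes at most $8V^H$.

For (b) we use mutual information $I$ and entropy $H$, in nats. By Pinsker's inequality,
\[
2\,(3/8)^2\,\Pr[c_j\text{ satisfies (b)}]\le I(c_j;O_t\mid Y_j)=I(c_j;Z\mid Y).
\]
The equality holds because the other coordinates of $Y$ are independent of $c_j$. Given $Y$, the sellers' types remain independent, so the chain rule gives
\[
\sum_jI(c_j;Z\mid Y)\le I(c_1,\dots,c_m;Z\mid Y)\le H(Z\mid Y).
\]
Given $Y$, the coordinate $Z_j$ is $0$ if $j$ is not rich, and takes at most $1+\ell_j/t$ values otherwise. Hence
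\[
H(Z\mid Y)\le\sum_j\E\bigl[\one_{\ell_j\ge t}\,\ln(1+\ell_j/t)\bigr].
\]
Since $\int_0^\ell\ln(1+\ell/t)\,dt=2\ell\ln2$, condition (b) contributes at most $\frac{32}9\cdot2\ln2\cdot4V^H\le20V^H$.

For (c), fix $i$ and let $f_j=\Pr[\sigma_i>t\mid c_j]-\Pr[\sigma_i>t]$. These are the projections of $\one_{\sigma_i>t}$ on the spaces of mean-zero functions of each $c_j$, which are mutually orthogonal. By Bessel's inequality, $\sum_j\E[f_j^2]\le\Pr[\sigma_i>t]$. So the expected number of sellers who satisfy (c) is at most $16\sum_i\Pr[\sigma_i>t]$. This contributes at most $16V^H$.
\end{proof}

Set $z_j=3\zeta_j$ and $h_i=48\,\E[\sigma_i]$. The cost is at most $(132+48)V^H=180V^H$, as required.

\paragraph{Few sellers are directly attractive}
Fix a buyer $i$ and a bid $b$, and let $\pi=\pi_i(b)$. We may assume that $\pi<1/128$, as otherwise there is nothing to prove. Let $\theta_k=b_{ik}-c_{ik}$ for each neighbor $k$ of $i$, and $\theta_k=-\infty$ for other sellers. By Claim~\ref{cl:remove}, $b$ is active whenever some $\theta_k$ exceeds $w_k$. Let $D_k$ be the event $\theta_k>\ell_k$. It depends only on $c_k$, so these events are independent.

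\begin{claim}\label{cl:direct}
$\Pr[\bigcup_kD_k]\le2\pi$.
\end{claim}

\begin{proof}
Let $d_k=\Pr[D_1\cup\dots\cup D_k]$ and $d_0=0$. Consider the event that $D_k$ occurs, no earlier $D_{k'}$ occurs, and $w_k\le\ell_k$. These events are disjoint, and $b$ is active on each. If $d_{k-1}\le1/2$, then by \eqref{eq:markov} the $k$-th event has probability at least
\[
\Pr[D_k]\bigl(1-d_{k-1}-\tfrac14\bigr)\ge\tfrac12\Pr[D_k](1-d_{k-1})=\tfrac12(d_k-d_{k-1}).
\]
By induction, $d_k\le2\pi<1/2$ for every $k$.
\end{proof}

Let $G_t$ be the event that some seller $k$ who is rich at scale $t$ has $\theta_k>t(Z_k+1)$. This event is determined by $O_t$. It implies that $\theta_k>\min\{w_k,\ell_k\}$, so that $b$ is active or $D_k$ occurs. Therefore
\begin{equation}\label{eq:G}
\Pr[G_t]\le3\pi .
\end{equation}

\paragraph{Selecting the intended seller}
Fix $j$ and a type $c_j$ with $\theta_j>h_i+z_j(c_j)$. The interval $(16\,\E[\sigma_i],\ \theta_j/3)$ is longer than $\zeta_j(c_j)$. So it contains a scale $t$ at which $c_j$ is not bad. Conditional on $c_j$, we have the following bounds.
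\begin{itemize}
\item The event $w_j>\ell_j$ has probability at most $1/4$, by \eqref{eq:markov}.
\item The event $\bigcup_{k\ne j}D_k$ has probability at most $2\pi$, by independence and Claim~\ref{cl:direct}.
\item The event $G_t$ has probability at most $6\pi+3/8$, by \eqref{eq:G} and since (a) and (b) fail.
\item The event $\sigma_i>t$ has probability at most $1/16+1/4$, by Markov's inequality and since (c) fails.
\end{itemize}
So with conditional probability at least $\frac1{16}-8\pi=\frac1{16}(1-128\pi)$, none of them occurs. We show that $b$ then selects $j$.

Seller $j$ is not rich, so by Claim~\ref{cl:remove} her score is at least $\theta_j-\ell_j>3t-t=2t$. Any other seller $k$ who is not rich has score at most $\theta_k\le\ell_k<t$. A rich seller $k$ has $\theta_k\le t(Z_k+1)\le w_k+t$, so by Claim~\ref{cl:remove} her score is at most $t+\sigma_i\le2t$. Hence $b$ selects $j$. \qed

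\section{Conclusion}

A designer who wants both a worst-case guarantee and efficiency in large markets needs neither a prior nor a hybrid of two mechanisms. It is enough to clear the market, and to announce in advance which side the prices will favor. In a thin market the strategic bids act as take-it-or-leave-it offers, and in a thick market competition makes them nearly harmless.

We do not know the exact worst-case ratios. In bilateral trade the Coin-Flip mechanism is the random-offerer mechanism, whose ratio is below $0.461$ \citep{Jo26}. So the ratio for double auctions lies between $1/e$ and $0.461$, and it is natural to ask whether two traders are the worst case. The constants for matching markets can likely be much improved. The main open direction is traders with several units, for whom neither extreme of the clearing prices makes truthful bidding dominant.

\appendix

\section{Proof of Theorem~\ref{thm:offering}}\label{app:offering}

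The argument is that of \citet{BWZ26}. Choose $M>0$ with $v\le M$ and $c\ge-M$. Replacing $v$ by $\max\{v,-M\}$ and $c$ by $\min\{c,M\}$ changes neither side of the inequality, so we assume that both are bounded.

Let $v(y)$ and $c(x)$ be nonincreasing and nondecreasing quantile functions on $(0,1)$, and let $R=\{(x,y)\mid v(y)>c(x)\}$. The sections of $R$ are intervals that start at $0$. Let $\bar x(y)$ and $\bar y(x)$ be their lengths.

Fix $s\in(0,1)$, and let $\alpha=e^{-s}$ and $\beta=e^{s-1}$. For each $y$ with $\bar x(y)>0$, let the buyer with quantile $\alpha y$ offer the price $c(\beta\bar x(y))$. It is accepted with probability at least $\beta\bar x(y)$. Since $\alpha\beta=1/e$, these offers and their mirror image give
\begin{align*}
e\,\Pi_B&\ge\iint_R\bigl(v(\alpha y)-c(\beta\bar x(y))\bigr)\,dx\,dy,\\
e\,\Pi_S&\ge\iint_R\bigl(v(\alpha\bar y(x))-c(\beta x)\bigr)\,dx\,dy .
\end{align*}
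For a bounded monotone function $f$ and $L\in(0,1]$, we claim that
\begin{equation}\label{eq:identity}
\int_0^1\Bigl(s\int_0^Lf(e^{-s}y)\,dy+(1-s)\,L\,f(e^{-s}L)\Bigr)ds=\int_0^Lf(y)\,dy .
\end{equation}
Indeed, $h(s)=\int_0^Lf(e^{-s}y)\,dy=e^s\int_0^{e^{-s}L}f$ is Lipschitz, and $h'(s)=h(s)-Lf(e^{-s}L)$ almost everywhere. So the integrand in \eqref{eq:identity} is the derivative of $-(1-s)h(s)$, and the integral equals $h(0)$.

Multiply the bound on $\Pi_B$ by $s$ and the bound on $\Pi_S$ by $1-s$. Add them and integrate over $s$. By \eqref{eq:identity} with $L=\bar y(x)$, the terms with $v$ sum to $\iint_Rv(y)$. By \eqref{eq:identity} with $L=\bar x(y)$ and with $1-s$ in place of $s$, the terms with $c$ sum to $-\iint_Rc(x)$. Hence
\[
\frac e2(\Pi_B+\Pi_S)\ge\iint_R\bigl(v(y)-c(x)\bigr)\,dx\,dy=\E[(v-c)^+],
\]
as required. \qed

\section{Proof of Lemma~\ref{lem:conservative}}\label{app:conservative}

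Let $\hat w_j=\max_{k\ne j}w_j(X-k)$ be the largest marginal contribution of $j$ after one other seller is removed. If $m=1$, let $\hat w_j=w_j(X)$. By Theorem~\ref{thm:assignment}(1), $\hat w_j\ge w_j(X)$.

\begin{claim}
$\sum_j\hat w_j\le2W(X)$.
\end{claim}

\begin{proof}
This is clear if $m=1$. Otherwise, let $f(j)\ne j$ attain the maximum for $j$, and let $R$ contain one seller from each cycle of the map $f$. The arcs $j\to f(j)$ with $j\notin R$ form an acyclic graph. So some order of the sellers puts each $j\notin R$ before $f(j)$. Any order that starts with $R$ puts each $j\in R$ before $f(j)$.

Start with the buyers alone and add the sellers in either order. The increments of $W$ are nonnegative and sum to $W(X)$. By Theorem~\ref{thm:assignment}(1), a seller $j$ who is added before $f(j)$ has an increment of at least $\hat w_j$. Summing over the two orders proves the claim.
\end{proof}

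Set $h_i=0$ and $z_j(c_j)=2\,\E[\hat w_j\mid c_j]$. Without overbidding, $W(X)$ is at most the realized GFT. So the cost is at most $4\,\GFT^H$.

Fix $i$ and $b$, and write $\theta_k=b_{ik}-c_{ik}$ for the neighbors $k$ of $i$. Fix $j$ and a type $c_j$ with $\theta_j>z_j(c_j)$. Let $A$ be the event that some $k\ne j$ has $\theta_k>w_k(X-i-j)$. By (E2), $A$ is independent of $c_j$. By Theorem~\ref{thm:assignment}(1), $b$ is active on $A$. By Markov's inequality, $\Pr[\hat w_j\ge\theta_j\mid c_j]\le1/2$. So with conditional probability at least $\frac12-\pi_i(b)$, the event $A$ fails and $\theta_j>\hat w_j$.

In that case the score of $j$ is positive, since $\hat w_j\ge w_j(X-i)$. The score of any other neighbor $k$ is
\begin{align*}
\theta_k-w_k(X-i)&\le w_k(X-i-j)-w_k(X-i)\\
&=w_j(X-i-k)-w_j(X-i)\\
&\le\hat w_j-w_j(X-i)\ <\ \theta_j-w_j(X-i).
\end{align*}
The equality follows by writing both sides in terms of $W$, and the next step uses Theorem~\ref{thm:assignment}(1). Hence $b$ selects $j$ with conditional probability at least $\frac12\bigl(1-2\pi_i(b)\bigr)$. \qed

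\end{document}
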